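\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HB}{{\rm HB}}
\newcommand{\SW}{{\rm SW}}

\begin{document}

\title[Potts dynamics at a first-order transition]{The exact time scale of Potts dynamics at a first-order transition in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the $q$-state Potts model on the torus $(\Z/L\Z)^d$ at its transition point, with $d\ge3$ and $q$ large. Borgs, Chayes and Tetali showed that the mixing times of the Swendsen--Wang and heat-bath dynamics lie between two exponentials of $L^{d-1}$. We prove that, for both dynamics,
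\[
\lim_{L\to\infty}L^{1-d}\log t_{\rm mix}\;=\;2\tau\;,
\]
where $\tau$ is the surface tension between the ordered and the disordered phase. We also prove that, on a time scale with this exponent, the phase of the system converges to a two-state Markov chain whose rates are in the ratio $q:1$.
\end{abstract}

\maketitle

\section{Introduction}

This article determines how long the standard dynamics of the Potts model take to move between coexisting phases. For large $q$, one disordered phase and $q$ ordered phases coexist at the transition point. On a torus of side $L$, the cheapest passage between order and disorder should create a slab of one phase inside the other. The slab has two faces of area $L^{d-1}$, which suggests
\begin{equation}\label{pred}
t_{\rm mix}\;=\;\exp\{(2\tau+o(1))\,L^{d-1}\}\;,
\end{equation}
with $\tau$ the order--disorder surface tension. This is the slowing down that the multicanonical method of Berg and Neuhaus \cite{BN} was designed to avoid. Borgs, Chayes and Tetali \cite{BCT} proved upper and lower bounds of order $L^{d-1}$ on $\log t_{\rm mix}$, with different constants. To our knowledge, even the existence of the exponent was open for $d\ge3$.

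\subsection*{The tunnelling time scale}
We prove \eqref{pred} in every dimension $d\ge3$, for every fixed and sufficiently large $q$. The exponent is the same for the heat-bath and the Swendsen--Wang dynamics, so cluster updates gain nothing at this order. We then show that, after a change of time, the system alternates between order and disorder as a Markov chain.

\subsection*{Comments on the proof}
For the lower bound on the time, we estimate the probability that half of the bonds are open. A chessboard estimate and an isoperimetric inequality show that only approximate slabs matter. Such a slab may still have holes, which save a fraction of the two interfaces. We cut the torus into four pieces and apply H\"older's inequality to their transfer matrices. The cuts are placed so that the side walls of each hole cost more than closing it. Once the holes are closed, monotonicity gives the constant $2\tau$.

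For the upper bound, we turn an arbitrary configuration into a disordered one by widening a slab. An inequality of FKG type shows that a disordered slab of any width can be inserted at cost $2\tau L^{d-1}$, whatever the spins outside. No monotonicity of the dynamics is needed, and the heat-bath dynamics has none.

The Markov chain limit follows the resolvent method of Landim, Marcondes and Seo \cite{LMS}, in which one shows that the solution of a resolvent equation is nearly constant on each phase.

\subsection*{Background}
The transition was shown to be of first order for large $q$ by Koteck\'y and Shlosman \cite{KS}, through chessboard estimates \cite{FILS}. Surface tensions were studied in \cite{LMMRS,MMRS} and finite-size scaling in \cite{BKM}.

Slow mixing of the Swendsen--Wang dynamics was proved on the complete graph in \cite{GJ}, and on tori in \cite{BCF} and then \cite{BCT}. Gheissari and Lubetzky \cite{GL} proved exponentially slow mixing in the plane for all $q>4$. Gheissari and Sinclair \cite{GS} showed that, for large $q$, the random-cluster dynamics equilibrates quickly within each phase. For the planar Ising model with free boundary, the exponent of the gap was identified with a surface tension in \cite{Ma,CGMS}.

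Three of our tools have well-known precedents. The choice of cuts is a version of the minimal section argument used in \cite{Bo}. The insertion of a slab is close in spirit to the wetting inequalities of \cite{FP}. The exchange of two configurations along their disagreements comes from \cite{vdB}.

\subsection*{Organization}
Section \ref{s2} contains the statements. Section \ref{s3} constructs the surface tension and Section \ref{s4} controls the contours. The two halves of \eqref{pred} are the subject of Sections \ref{s5} and \ref{s6}. Section \ref{s7} completes the proofs, and two geometric lemmata are left to the appendix.

\section{Model and Main Results}\label{s2}

Fix $d\ge3$ and an integer $q$. Let $\T=(\Z/L\Z)^d$, with edge set $E$, and write $\Sigma=L^{d-1}$. The Potts measure on $\{1,\dots,q\}^\T$ is
\[
\mu(\sigma)\;=\;\frac1{Z_L}\exp\Big\{\beta\sum_{xy\in E}\mathbf 1\{\sigma_x=\sigma_y\}\Big\}\;.
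\]
Throughout, $\beta=\beta_c(q,d)$ is the transition point, $p=1-e^{-\beta}$ and $v=e^\beta-1$.

\subsection*{Dynamics}
In the heat-bath dynamics, each spin is resampled at rate one from its conditional law. In a Swendsen--Wang step, each monochromatic edge is opened independently with probability $p$, and each open cluster then receives an independent uniform colour. These steps occur at rate one. For either dynamics, $t_{\rm rel}$ is the inverse spectral gap and $t_{\rm mix}$ is the total variation mixing time.

\subsection*{Time scale}
For $a,b\in\{0,1\}$, let $Z^{ab}_{L,h}$ be the Potts partition function of the cylinder $(\Z/L\Z)^{d-1}\times\{1,\dots,h\}$. The bottom layer is free if $a=0$ and has colour $1$ if $a=1$. The index $b$ plays the same role for the top layer. The order--disorder surface tension is
\begin{equation}\label{tau}
\tau\;=\;-\lim_{L\to\infty}\frac1{L^{d-1}}\log\frac{Z^{01}_{L,L}}{\sqrt{Z^{00}_{L,L}\,Z^{11}_{L,L}}}\;.
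\end{equation}

\begin{thm}\label{t1}
For every $d\ge3$ there exists $q_0$ such that, for $q\ge q_0$, the limit \eqref{tau} exists and both dynamics satisfy
\[
\lim_{L\to\infty}\frac{\log t_{\rm rel}}{L^{d-1}}\;=\;\lim_{L\to\infty}\frac{\log t_{\rm mix}}{L^{d-1}}\;=\;2\tau\;.
\]
Moreover, $0<2\tau\le\beta_c$, and $2\tau/\beta_c\to1$ as $q\to\infty$.
\end{thm}

\subsection*{Reduced model}
Let $\chi(\sigma)=1$ if some colour occupies more than half of the sites, and $\chi(\sigma)=0$ otherwise.

\begin{thm}\label{t2}
Let $q\ge q_0$, and let $\sigma(\cdot)$ be either dynamics. There exist times $\theta_L=\exp\{(2\tau+o(1))L^{d-1}\}$ with the following property. If $a\in\{0,1\}$ and $\sigma(0)$ has law $\mu(\,\cdot\mid\chi=a)$, then the finite-dimensional distributions of $\chi(\sigma(\theta_Lt))$ converge to those of the Markov chain that starts at $a$, jumps from $0$ to $1$ at rate $q$, and jumps from $1$ to $0$ at rate $1$.
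\end{thm}

\subsection*{Comments and Remarks}
Passing to discrete time changes $t_{\rm rel}$ and $t_{\rm mix}$ by polynomial factors only. By Ullrich's comparison \cite{U2}, Theorem \ref{t1} also holds for the single-bond dynamics of the random-cluster model. We do not determine the subexponential factor in $\theta_L$, and the proof does not cover small $q$.

\subsection*{Bonds and known results}
A bond configuration is a set $\omega\subset E$ of open edges. We also say that open edges are in state $1$ and closed edges in state $0$. The Edwards--Sokal measure is
\[
\nu(\sigma,\omega)\;=\;Z_L^{-1}\,v^{|\omega|}\,\mathbf 1\{\sigma_x=\sigma_y\text{ for all }xy\in\omega\}\;.
\]
Its marginals are $\mu$ and the random-cluster measure $\phi$. We use the FKG inequality, the domain Markov property and the comparison of boundary conditions \cite{Gr}. Free and wired measures on a set $U$ are written $\phi^{\rm f}_U$ and $\phi^{\rm w}_U$. For a slab, wiring means that its two end layers are identified to one point.

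The constants $c,C$ depend only on $d$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to large volumes and may depend on $q$ and on other fixed parameters. We need three facts from Pirogov--Sinai theory, valid for large $q$; see \cite{BKM} and \cite[Sections 1 and 6]{BCT}.
\begin{itemize}
\item[(P1)] $|\beta_c-d^{-1}\log q|\le C$.
\item[(P2)] There is a number $\ff$ such that $\log Z_L=\ff L^d+O(1)$.
\item[(P3)] $\phi(|\omega|\ge|E|/2)\to q/(q+1)$.
\end{itemize}
Given the other edges, an edge is closed with probability at least $e^{-\beta}$. By (P1), it is in either state with probability at least $1/(2q)$.

\section{The surface tension}\label{s3}

This section shows that the boundary terms of the cylinder do not depend on its shape.

\begin{prop}\label{p-s}
There exist numbers $s_{ab}$ such that, as $h\to\infty$ and uniformly in $L\ge h$,
\[
\log Z^{ab}_{L,h}\;=\;(\ff h-s_{ab}+o(1))\,\Sigma\;.
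\]
In particular $2\tau=2s_{01}-s_{00}-s_{11}$. Furthermore, $2\tau\le\beta$.
\end{prop}

\subsection*{Transfer matrices}
A \emph{layer} is a coordinate hyperplane of vertices, and a \emph{plane} lies halfway between two consecutive layers. Give an edge the label $\ell_e=0$ if it is closed, and the colour of its endpoints if it is open. The Edwards--Sokal weight is then
\begin{equation}\label{vert}
\prod_x\prod_{e\ni x}u(\sigma_x,\ell_e)\;,\qquad u(s,0)=1\;,\quad u(s,\ell)=\sqrt v\;\mathbf 1\{s=\ell\}\ \text{ for }\ell\ge1\;.
\end{equation}
Summing over the variables inside a layer gives a matrix $T$, indexed by the labels on the two adjacent planes. It has the form $B\Delta B^{\mathsf T}$, where $\Delta\ge0$ is diagonal and indexed by the spins of the layer. Thus $T$ is positive semidefinite. The same holds for the lateral transfer matrices of a cylinder.

Consequently $n^{-1}\log\tr T^n$ is nonincreasing in $n$, so the logarithm of the partition function per site is nonincreasing in each side of a torus. By (P2), a torus with $N$ vertices and all sides at least $K$ has a partition function $Z$ with
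\begin{equation}\label{Z}
0\;\le\;\log Z-\ff N\;\le\;O(N/K^d)\;.
\end{equation}

For a horizontal plane $\Pi$, let $D(\Pi)$ be the event that all edges crossing $\Pi$ are closed. Let $O(\Pi)$ be the event that these edges, and all edges of the layer just above $\Pi$, are open. Set $c_L=v^\Sigma p^{(d-1)\Sigma}$. For opposite planes $\Pi_0,\Pi_1$ of $(\Z/L\Z)^{d-1}\times\Z/2h\Z$,
\begin{equation}\label{OD}
Z\,\phi\big(O(\Pi_1)\cap D(\Pi_0)\big)\;=\;q\,c_L\,(Z^{01}_{L,h})^2\;.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p-s}]
Allow the cylinder to have lateral sides $n_1,\dots,n_{d-1}$, and let
\[
\zeta\;=\;(n_1\cdots n_{d-1})^{-1}\log Z^{ab}-\ff h\;.
\]
Put $K=\lceil h^{1/d}\rceil$. Making the vertical direction periodic changes $\zeta$ by $O(1)$. Hence, by \eqref{Z}, $\zeta=O(1)$ whenever all $n_j\ge K$.

Regard $\zeta$ as a function of one side $n$. It is nonincreasing. So is $n[\zeta(n)-\zeta(\infty)]$, which is proportional to $\log\tr(T/\|T\|)^n$ for the lateral matrix $T$. Therefore $\zeta(n)-\zeta(\infty)=O(K/n)$. Applying this to each side in turn gives
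\[
\zeta(L,\dots,L)\;=\;\zeta^{ab}_\infty(h)+O(h^{1/d}/L)\;,
\]
where $\zeta^{ab}_\infty(h)$, the limit as $L\to\infty$, is bounded in $h$.

We show that $\zeta^{ab}_\infty(h)$ converges. For the vertical matrix, $Z^{aa}_{L,h}=\langle y,T^hy\rangle$ with a vector $y$ independent of $h$. Thus
\[
Z^{aa}_{L,h+1}\;\le\;\|T\|\,Z^{aa}_{L,h}\;\le\;Z_L^{1/L}\,Z^{aa}_{L,h}\;,
\]
and $\zeta^{aa}_\infty$ is nonincreasing by (P2). Next, let $F_1=q^{-k}$, where $k$ counts the clusters that meet the top layer. Then
\begin{equation}\label{F1}
Z^{01}_{L,h}/Z^{00}_{L,h}\;=\;\phi^{\rm f}(F_1)\;.
\end{equation}
The function $F_1$ is increasing in $\omega$, so \eqref{F1} increases when layers are added at the bottom. Hence $\zeta^{01}_\infty-\zeta^{00}_\infty$ is nondecreasing. The three limits therefore exist, and we call them $-s_{ab}$.

Finally, take $L$ even and $h=L/2$. We have $Z_L\phi(O(\Pi_1))=qc_LZ^{11}_{L,L}$ and $Z_L\phi(D(\Pi_0))=Z^{00}_{L,L}$. With \eqref{OD} and (P2), this gives
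\[
e^{-(2\tau+o(1))\Sigma}\;=\;\frac{\phi(D(\Pi_0)\mid O(\Pi_1))}{\phi(D(\Pi_0))}\;\ge\;e^{-\beta\Sigma}\;.\qedhere
\]
\end{proof}

\section{Contours}\label{s4}

Here we prove a Peierls estimate whose constant is sharp as $q\to\infty$, and we define the ordered region of a configuration. Set $r=\lceil\log^2L\rceil$ and $w=\lfloor\sqrt L\rfloor$. Distances are taken in the maximum norm. Paths use lattice edges, while $*$-connectivity allows all steps of length one. A quantity is \emph{negligible} if it is $O(L^{-m})$ for every $m$.

The \emph{star} of a vertex $x$ is the list of states of its $2d$ edges. Call $x$ \emph{$a$-good} if they all equal $a$, and \emph{bad} if it is neither $0$-good nor $1$-good. If $x$ has $k$ open edges, define
\[
b(x)\;=\;\begin{cases}2d-k&\text{if two opposite edges at $x$ are open,}\\ 2d(1-2^{-k})-k&\text{otherwise.}\end{cases}
\]
In the second case $k\le d$. If $k=d$, we call $x$ a \emph{corner}, and $b(x)\ge d-3/4$. If $k<d$, then $b(x)\ge k$, because the concave function $d-k-d2^{-k}$ is nonnegative at $k=0$ and at $k=d-1$. In particular, $b\ge1$ at bad vertices. Write $b(Y)=\sum_{x\in Y}b(x)$.

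\begin{lem}\label{l-ch}
Fix $\epsilon>0$ and consider a torus with sides in $[\epsilon L,2L]$. The probability that the vertices of a set $Y$ have prescribed stars is at most $O(1)\prod_{x\in Y}Ce^{-\beta b(x)/2}$.
\end{lem}

\begin{proof}
Let $K$ be the largest even integer not exceeding any side. Insert the constraints in the vertex factors of \eqref{vert}. The constrained sum is $\tr(A_1\cdots A_n)$, with one matrix per layer. H\"older's inequality for Schatten norms bounds it by
\[
\prod_i\|A_i\|_n\;\le\;\prod_i\|A_i\|_K\;=\;\prod_i\big[\tr(A_iA_i^{\mathsf T})^{K/2}\big]^{1/K}\;.
\]
Each trace is the weight of a torus filled with one layer and its mirror images. Repeating this in every direction gives the bound $\prod_xZ_K(x)^{1/K^d}$. Here $Z_K(x)$ is the weight of $(\Z/K\Z)^d$ filled with mirror images of the constraint at $x$.

If $x\notin Y$, then $Z_K(x)=Z_K$. If $x\in Y$, the constraint determines all bonds, and each vertex has $k$ open edges. If two opposite edges are open, every cluster has at least $K$ vertices. Otherwise every cluster has $2^k$ vertices. By (P1), in both cases
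\[
Z_K(x)^{1/K^d}\;\le\;Cv^de^{-\beta b(x)/2}
\]
for large $L$. Since $v^d\le e^\ff$, the claim follows from (P2) and \eqref{Z}.
\end{proof}

A \emph{contour} is a $*$-component of the bad vertices. It is \emph{small} if it has fewer than $r$ vertices. Let $\mc B$ be the union of the other contours. The \emph{hull} $\bar\gamma$ of a small contour consists of $\gamma$ and the vertices it encloses, so that $|\bar\gamma|\le|\gamma|^d$. Let $\mc H$ be the union of the hulls. By Lemma \ref{l-hull}, the components of $\mc H$ have diameter less than $r$, and $\mc H^c$ is connected. A set is \emph{coarse} if each of its $*$-components has at least $r$ vertices.

\begin{lem}\label{l-pe}
Fix $\delta>0$, and let $q$ be large in terms of $d$ and $\delta$.
\begin{enumerate}
\item On the tori of Lemma \ref{l-ch}, the probability that there is a coarse set $Y$ of bad vertices with $b(Y)\ge B$ is $O(e^{-\kappa B})$, where $\kappa=\beta/2-C$.
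\item On $\T$, $\phi(|\mc H|>\delta L^d)=O(\exp\{-\delta L^d/(2r^d)\})$.
\item For two independent samples of $\phi$, the probability that $\mc H\cup\mc H'$ contains a path of diameter $w$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
At most $C^n$ $*$-connected sets of size $n$ contain a given vertex. For (1), sum Lemma \ref{l-ch} over $Y$ and its stars, and extract the factor $e^{-\kappa B}$. If the constant in $\kappa$ is large, the remaining sum is at most $\exp\{CL^d\sum_{n\ge r}2^{-n}\}$, which is bounded.

For (2), note that
\[
e^{|\mc H|/r^d}\;\le\;\prod_{\gamma\text{ small}}\big(1+2(|\gamma|/r)^d\big)\;.
\]
Expand the product and apply Lemma \ref{l-ch}. Its mean is at most
\[
O(1)\exp\Big\{2(L/r)^d\sum_{n\ge1}n^d(Ce^{-\beta/2})^n\Big\}\;.
\]
Markov's inequality now gives (2).

In (3), the path yields distinct small contours $\gamma_1,\dots,\gamma_m$, each from one of the samples, whose consecutive hulls are within distance one. Their total size $n$ is at least $w$. There are at most $L^dC^n$ such sequences. Contours from the same sample are disjoint, so each sequence has probability $O((Ce^{-\beta/2})^n)$.
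\end{proof}

\subsection*{The ordered region}
For $U\subset\T$, let $\partial U$ be its edge boundary, and let $P_j(U)\Sigma$ be the number of edges of $\partial U$ in direction $j$. Set
\[
P(U)\;=\;\sum_jP_j(U)-\tfrac34\min_jP_j(U)\;.
\]

\begin{lem}\label{l-O}
Each bond configuration determines a set $\mc O\subset\T$ such that
\begin{enumerate}
\item every $x\notin\mc H\cup\mc B$ is $\mathbf 1_{\mc O}(x)$-good;
\item every edge of $\partial\mc O$ has an endpoint in $\mc B$, and $P(\mc O)\Sigma\le b(\mc B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ consist of the corners and of the vertices with two opposite open edges. Charge an edge of $\partial V$ to its endpoint in $V$ if it is closed, and to its other endpoint if it is open. Only bad vertices are charged. Give weight $1/4$ to the edges in any one direction and weight $1$ to the others. By the bounds on $b$ above, the total weight charged to $x$ is at most $b(x)$.

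The bad vertices of a plaquette belong to a single contour. Hence the edges charged to a small contour $\gamma$ meet each plaquette an even number of times. They therefore form the boundary of a set $U_\gamma\subset\bar\gamma$. Let $\mc O$ be the symmetric difference of $V$ and all the sets $U_\gamma$. It agrees with $V$ outside $\mc H$, and $\partial\mc O$ consists of the edges charged to $\mc B$.
\end{proof}

If $\mc B=\varnothing$, then $\mathbf 1_{\mc O}$ is a constant $a$, and we say that $\Omega_a$ occurs. By Lemma \ref{l-pe}(1), the complement of $\Omega_0\cup\Omega_1$ has negligible probability. On $\Omega_a\cap\{|\mc H|\le\delta L^d\}$, the density of open edges is within $\delta$ of $a$. Thus (P3) gives
\begin{equation}\label{ph}
\phi(\Omega_0)\to\frac1{q+1}\;,\qquad\phi(\Omega_1)\to\frac q{q+1}\;,\qquad\nu(\chi=a\mid\Omega_a)\to1\;.
\end{equation}
The last limit holds because the spins in $\mc H^c$ are independent and uniform on $\Omega_0$, and all equal on $\Omega_1$.

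\section{The bottleneck}\label{s5}

Let $\mc M$ be the event that $|\omega|$ is within $1$ of $|E|/2$. The goal of this section is the following estimate.

\begin{prop}\label{p-b}
For large $q$, $\phi(\mc M)\le\exp\{-(2\tau-o(1))\Sigma\}$. Moreover, for each $\eta>0$ and $q$ large in terms of $\eta$, $\phi(\mc M)=O(e^{-(2-4\eta)\kappa\Sigma})$.
\end{prop}

\subsection*{The cost of two interfaces}
For a layer $t$, let $X^a(t)$ be the set of its vertices from which a path with no $a$-good vertex reaches distance $r$. This set measures the holes in phase $a$ at height $t$. Put
\[
\alpha=1-\frac1{d-1}\;,\qquad\alpha'=1-\frac1d\;.
\]

\begin{lem}\label{l-w}
Let $\epsilon L\le h\le L$, and let $\Pi_0,\Pi_1$ be opposite planes of $(\Z/L\Z)^{d-1}\times\Z/2h\Z$. Let $t^a_\pm$ be the two layers at distance $2r+1/2$ from $\Pi_a$. For $\rho_0,\rho_1\in[0,1/2]$,
\[
\phi\big(|X^a(t^a_\pm)|\le\rho_a\Sigma\text{ for all four layers}\big)\;\le\;\exp\big\{\big[-2\tau+C\beta(\rho_0^{\alpha'}+\rho_1^{\alpha'})+o(1)\big]\Sigma\big\}\;.
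\]
\end{lem}

\begin{proof}
\emph{Closing the holes.} A layer has at most $\exp\{C\rho^{\alpha'}\Sigma\}$ subsets of size at most $\rho\Sigma$. Fix the four sets $X^a(t^a_\pm)$, and put all edges incident to $X^a(t^a_\pm)$ in state $a$. This costs a factor at most $2q$ per edge. No $a$-good vertex near $\Pi_a$ is lost, so the four sets become empty. It thus suffices to treat $\rho_0=\rho_1=0$.

\emph{Two walls.} Fix $a$ and work near $\Pi_a$. Let $\mc K_+$ consist of the layers above $t^a_+$ and of the vertices joined to them through vertices that are not $a$-good. Define $\mc K_-$ symmetrically. Let $\mc W_a$ be the event that both sets stay at distance more than $r+1$ from $\Pi_a$. It occurs when $X^a(t^a_\pm)=\varnothing$.

On $\mc W_a$, let $U_\pm$ be the component of the complement of $\mc K_\pm$ on the side of $\Pi_a$. Let $\Gamma_\pm$ be its inner vertex boundary, which consists of $a$-good vertices. Set
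\[
U\;=\;(U_+\cap U_-)\setminus(\Gamma_+\cup\Gamma_-)\;.
\]
The event that $\mc W_a$ occurs and $U$ takes a given value does not depend on the edges inside that set. Condition on $U$ and on all other edges. If $a=0$, the boundary condition induced on $U$ is free.

If $a=1$, we claim that each of $\Gamma_\pm$ is connected by open edges incident to it. Lift the picture to $\Z^d$, with $\mc K_+$ containing a half-space. Then $U_+$ and its complement are connected. Any two edges of $\partial U_+$ are linked by a chain of such edges in which consecutive ones share a plaquette; this is the argument of \cite{Ti}. Indeed, a class for this relation meets each plaquette, and hence each cycle, an even number of times. But any two edges of $\partial U_+$ lie on a cycle that crosses $\partial U_+$ only there. Two $1$-good vertices of a plaquette are joined by open edges incident to them, so the claim follows. The boundary of $U$ is therefore wired into at most two classes. Merging them changes probabilities by a factor at most $q$.

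\emph{Forcing the planes.} Let $S$ be the slab of $6r$ layers centred at $\Pi_a$. By comparison of boundary conditions and Proposition \ref{p-s}, the conditional probability of $O(\Pi_1)$ for $a=1$ is at least
\[
q^{-1}\phi^{\rm w}_S(O(\Pi_1))\;\ge\;q^{-1}c_L\,\frac{(Z^{11}_{L,3r})^2}{Z^{11}_{L,6r}}\;=\;c_L\,e^{-(s_{11}+o(1))\Sigma}\;.
\]
That of $D(\Pi_0)$ for $a=0$ is at least
\[
\phi^{\rm f}_S(D(\Pi_0))\;=\;\frac{(Z^{00}_{L,3r})^2}{Z^{00}_{L,6r}}\;=\;e^{-(s_{00}+o(1))\Sigma}\;.
\]
The two slabs are disjoint, so these bounds may be applied in turn. With \eqref{Z} and \eqref{OD}, they give
\[
\phi(\mc W_0\cap\mc W_1)\,c_L\,e^{-(s_{00}+s_{11}+o(1))\Sigma}\;\le\;\phi\big(O(\Pi_1)\cap D(\Pi_0)\big)\;\le\;c_L\,e^{-(2s_{01}+o(1))\Sigma}\;.\qedhere
\]
\end{proof}

\subsection*{Proof of Proposition \ref{p-b}}
\emph{Reduction to approximate slabs.} Given $\eta$, take $\delta$ from Lemma \ref{l-g}. Take $q$ so large that $(2+\delta)\kappa>\beta\ge2\tau$. By Lemma \ref{l-pe}, we may discard an event of probability $O(e^{-(2+\delta)\kappa\Sigma})$ and assume that
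\[
b(\mc B)\le(2+\delta)\Sigma\;,\qquad|\mc H|\le\delta L^d\;.
\]
On $\mc M$, Lemma \ref{l-O} then shows that $\mc O$ satisfies the hypotheses of Lemma \ref{l-g}. We obtain a direction, say the vertical one, and heights $z_1$ and $z_0=z_1+L/2$. In each layer within $L/8$ of $z_a$, the set $\{\mathbf 1_{\mc O}\ne a\}$ has density at most $\eta$. In particular
\[
b(\mc B)\;\ge\;P_d(\mc O)\Sigma\;\ge\;(2-4\eta)\Sigma\;,
\]
which proves the second assertion.

\emph{Choice of the cuts.} Suppose that $\mathbf 1_{\mc O}(x)=a$ and that $x$ is at distance more than $r$ from $\mc B$. Within distance $r$ of $x$, every vertex that is not $a$-good lies in $\mc H$. Hence $x$ belongs to no set $X^a(t)$. The $r$-neighbourhood of $\mc B$ has $O(r^d\Sigma)$ vertices. Therefore, for all but $o(L)$ layers,
\begin{equation}\label{X}
|X^a(t)|\;\le\;|\{x\text{ in layer }t:\mathbf 1_{\mc O}(x)\ne a\}|+o(\Sigma)\;.
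\end{equation}

Let $\eta_k=2\eta\,2^{-k/(\alpha'-\alpha)}$, and fix an integer $k_0$. For each of the four choices of $a$ and of a sign, consider the sets of layers
\[
J_k\;=\;\{t:\ 2^{-k-4}L\le\pm(t-z_a)<2^{-k-3}L\}\;,\qquad0\le k\le k_0\;.
\]
Let $k\le k_0$ be the largest index for which some $t\in J_k$ satisfies
\begin{equation}\label{thin}
|X^a(t)|\;\le\;\eta_k\Sigma\;.
\end{equation}
By \eqref{X}, $k=0$ qualifies. Choose such a layer $t$. Cut the torus along the plane at distance $2r+1/2$ from $t$, on the side of $z_a$.

Suppose that $k<k_0$. By \eqref{X}, in all but $o(L)$ layers of $J_{k+1}$, the density of $\{\mathbf 1_{\mc O}\ne a\}$ lies between $\eta_{k+1}/2$ and $\eta$. By \eqref{BL} and Lemma \ref{l-O}(2), each such layer contains at least $c\eta_{k+1}^\alpha L^{d-2}$ vertices of $\mc B$. Discard the $5r$ layers at each end of $J_{k+1}$. Extend each remaining vertex of $\mc B$ to a $*$-connected subset of $\mc B$ of size $r$. The union is a coarse set of bad vertices, lying between $z_a$ and the cut, of size at least $g(k)\Sigma$, where
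\[
g(k)\;=\;c\,2^{-k}\eta_{k+1}^\alpha\ \text{ for }k<k_0\;,\qquad g(k_0)=0\;.
\]

\emph{H\"older's inequality.} There are $O(L^5)$ choices for the direction, the height $z_1$ and the four pairs $(k,t)$. Fix one. The cuts divide $\T$ into four slabs, of heights $h_i$ between $2^{-k_0-5}L$ and $L$. In each slab an event $E_i$ occurs that depends only on its stars. In the slab around $z_a$, it is the existence of the coarse sets just found. In each of the other two slabs, it is \eqref{thin} near both faces.

Let $A_i$ be the transfer matrix of the $i$-th slab restricted to $E_i$. Let $\phi_i$ be the measure on the torus formed by this slab and its mirror image, and let $E_i'$ be the mirror image of $E_i$. Then $\|A_i\|_2^2$ is the weight of $E_i\cap E_i'$ on that torus. Since $\tr(A_1A_2A_3A_4)\le\prod\|A_i\|_2$, \eqref{Z} gives
\[
\phi\Big(\bigcap_iE_i\Big)\;\le\;O(1)\prod_i\phi_i(E_i\cap E_i')^{1/2}\;.
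\]
Apply Lemma \ref{l-pe}(1) to the slabs around $z_0$ and $z_1$, and Lemma \ref{l-w} to the other two. The product is at most
\[
\exp\Big\{\Big[-2\tau+o(1)+\sum\big(C\beta\eta_k^{\alpha'}-\tfrac12\kappa\,g(k)\big)\Big]\Sigma\Big\}\;,
\]
where the sum runs over the four cuts.

We have $\eta_k^{\alpha'-\alpha}=(2\eta)^{\alpha'-\alpha}2^{-k}$, $\eta_{k+1}\ge c\eta_k$ and $\kappa\ge\beta/4$. So we can fix $\eta$, depending only on $d$, such that every term with $k<k_0$ is nonpositive. This choice fixes $\delta$ and the threshold for $q$. The remaining terms total at most $C\beta\eta_{k_0}^{\alpha'}$. Let $L\to\infty$, and then $k_0\to\infty$. \qed

\section{Interpolating between configurations}\label{s6}

We now prove two Poincar\'e inequalities for the heat-bath form $\mc E_\HB(f)=\sum_x\mu(\Var_xf)$. A function is \emph{symmetric} if it is invariant under permutations of the colours.

\begin{prop}\label{p-p}
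For large $q$ and uniformly in $f$,
\begin{equation}\label{P}
\Var_\mu f\;\le\;e^{(2\tau+o(1))\Sigma}\,\mc E_\HB(f)\;.
\end{equation}
If $f$ is symmetric, then also
\begin{equation}\label{WP}
\|f-\mu(f\mid\chi)\|^2_{L^2(\mu)}\;\le\;e^{o(\Sigma)}\,\mc E_\HB(f)+o(1)\,\|f\|_\infty^2\;.
\end{equation}
\end{prop}

We write $[s,t]$ for the union of the horizontal layers from $s$ to $t$. For $8w\le h\le L-w$, let
\[
S_h=[1,h]\;,\qquad C_h=[2w,h-2w]\;,\qquad I_h=[3w,h-3w]\;.
\]

\subsection*{Exchanging slabs}
For two Edwards--Sokal configurations $\xi,\xi'$, let $\mc D_h(\xi,\xi')$ consist of $I_h$ and of the vertices joined to it by edges on which their labels differ.

\begin{lem}\label{l-i}
Let $\xi$, $\xi'$ and $(\xi^h)$ be random Edwards--Sokal configurations, where $\xi^h$ has the spins of $\xi$ outside $S_h$. Suppose that the law of $\xi$ is at most $M\nu$, and that the law of each pair $(\xi^h,\xi')$ is at most $M\,\nu\otimes\nu$. Let $G$ be the event that $\mc D_h(\xi^h,\xi')\subset S_h$ for all $h$. Then, for every function $f$ of the spins,
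\[
\mathbb E\big[(f(\xi)-f(\xi'))^2\,\mathbf 1_G\big]\;\le\;M\,e^{o(\Sigma)}\,\mc E_\HB(f)\;.
\]
\end{lem}

\begin{proof}
If $B$ is a union of at most $8w$ horizontal layers, then
\begin{equation}\label{block}
\mu(\Var_Bf)\;\le\;e^{O(wL^{d-2})}\,\mc E_\HB(f)\;.
\end{equation}
This is the usual canonical path bound, as in \cite{Ma}. Order $B$ lexicographically, starting with $x_1$, and replace one sample by another site by site. Only $O(wL^{d-2})$ edges join an initial segment of $B$ to the rest of $B$. So exchanging two samples on that segment changes their joint weight by a factor $e^{O(wL^{d-2})}$, whatever the spins outside $B$. The Cauchy--Schwarz inequality along the path gives \eqref{block}.

Now exchange the spins of $\xi^h$ and $\xi'$ in $\mc D_h$, together with the labels of the incident edges. This map is an involution. It preserves $\nu\otimes\nu$ by \eqref{vert}, because the labels agree on $\partial\mc D_h$. Let $\sigma^h$ be the spin configuration obtained from $\xi^h$. Its law is at most $M\mu$. On $G$, it agrees with $\xi'$ in $I_h$ and with $\xi$ outside $S_h$.

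Hence, on $G$, consecutive spin configurations in the sequence
\[
\xi,\ \sigma^{8w},\ \dots,\ \sigma^{L-w},\ \xi'
\]
agree outside a deterministic union $B$ of at most $8w$ layers. They give the same value to $\mu(f\mid\sigma_{B^c})$. The squared increment of $f$, multiplied by $\mathbf 1_G$, therefore has mean at most $4M\mu(\Var_Bf)$. There are at most $L$ increments, so \eqref{block} proves the lemma.
\end{proof}

\subsection*{Inserting a disordered slab}
Let $A$ be the event that no open path joins the layer $L-\lfloor w/2\rfloor$ to $[0,L-w+1]$. Given the open clusters of that layer, the other bonds have a free law. Consequently,
\begin{equation}\label{dom}
\phi^{\rm f}_U\ \text{ is stochastically dominated by }\ \phi(\,\cdot\mid A)\qquad\text{for }U\subset[0,L-w+1]\;.
\end{equation}
We have $\Omega_0\subset A$. Also $\Omega_1\cap A=\varnothing$, since $\mc H^c$ is connected and meets every layer. Thus the total variation distance between $\phi(\,\cdot\mid A)$ and $\phi(\,\cdot\mid\Omega_0)$ is negligible.

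\begin{lem}\label{l-n}
Let $N_h$ be the event that no open path joins $S_h^c$ to $C_h$. Uniformly in $h$ and in the spins outside $S_h$,
\[
\nu(N_h\mid\sigma_{S_h^c})\;\ge\;e^{-(2\tau+o(1))\Sigma}\;.
\]
\end{lem}

\begin{proof}
Let $S=[0,h+1]$. The conditional law of the bonds incident to $S_h$ is $\phi^{\rm w}_S$, conditioned on a decreasing event: no open path through $S_h$ joins boundary sites of different colours. Since $N_h$ is decreasing, it suffices to bound $\phi^{\rm w}_S(N_h)$.

Let $N'\subset N_h$ be the event that $[w+1,h-w]$ contains no open path of diameter $w-2$. By \eqref{dom}, $\phi^{\rm f}_S(N')\to1$. Let $F=q^{-k}$, where $k$ counts the clusters that meet the end layers of $S$. Then
\[
\phi^{\rm w}_S(N')\;=\;\frac{\phi^{\rm f}_S(F\,\mathbf 1_{N'})}{\phi^{\rm f}_S(F)}\;,\qquad\phi^{\rm f}_S(F)\;=\;\frac{Z^{11}_{L,h+2}}{Z^{00}_{L,h+2}}\;.
\]
Condition on all edges not contained in $[0,w]$ or in $[h+1-w,h+1]$. They determine $N'$. As $F$ is increasing, its conditional mean is smallest when they are all closed. By \eqref{F1},
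\[
\phi^{\rm w}_S(N')\;\ge\;\phi^{\rm f}_S(N')\,\Big(\frac{Z^{01}_{L,w+1}}{Z^{00}_{L,w+1}}\Big)^2\,\frac{Z^{00}_{L,h+2}}{Z^{11}_{L,h+2}}\;.
\]
By Proposition \ref{p-s}, the right-hand side equals $e^{-(2\tau+o(1))\Sigma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-p}]
Let $\xi$ have law $\nu$. Obtain $\xi^h$ by resampling the spins of $S_h$ and their incident edges, conditionally on the rest and on $N_h$. Let $\xi'$ be independent of all these, with law $\nu(\,\cdot\mid\Omega_0)$. By Lemma \ref{l-n} and \eqref{ph}, Lemma \ref{l-i} applies with $M=e^{(2\tau+o(1))\Sigma}$.

We claim that $\mathbb P(G\mid\xi)\to1$ uniformly in $\xi$. If $\mc D_h$ leaves $S_h$, then $C_h$ contains a path of diameter $w$ whose edges are open in $\xi^h$ or in $\xi'$. This is an increasing event. Given $\xi$ and the open clusters of $S_h^c$ in $\xi^h$, the remaining bonds of $\xi^h$ have law $\phi^{\rm f}_U$ with $C_h\subset U\subset S_h$. By \eqref{dom}, we may replace them by a sample of $\phi(\,\cdot\mid\Omega_0)$, up to a negligible error. On $\Omega_0$, all open edges lie in $\mc H$. The claim now follows from Lemma \ref{l-pe}(3) and a union bound over $h$.

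Take an independent copy $\tilde\xi$ of $\xi$, with its own resamplings and with the same $\xi'$. Let $\tilde G$ be the corresponding event. For large $L$, $\mathbb P(G\cap\tilde G\mid\xi,\tilde\xi)\ge1/2$, and so
\[
\Var_\mu f\;\le\;\mathbb E\big[(f(\xi)-f(\tilde\xi))^2\mathbf 1_{G\cap\tilde G}\big]\;\le\;4\,\mathbb E\big[(f(\xi)-f(\xi'))^2\mathbf 1_G\big]\;.
\]
This proves \eqref{P}.

For \eqref{WP}, let $\Omega^0=\Omega_0$. For $1\le i\le q$, let $\Omega^i$ be the part of $\Omega_1$ on which $\mc H^c$ has colour $i$. On $\Omega^i$, every edge with an endpoint outside $\mc H$ has label $i$. Take $\xi,\xi'$ independent with law $\nu(\,\cdot\mid\Omega^i)$, and take $\xi^h=\xi$. Then $M=O(1)$, and $\mathbb P(G)\to1$ by Lemma \ref{l-pe}(3). Hence the variance of $f$ given $\Omega^i$ is bounded by the right-hand side of \eqref{WP}. If $f$ is symmetric, its means on $\Omega^1,\dots,\Omega^q$ coincide. Now use \eqref{ph}.
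\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s7}

The Swendsen--Wang Dirichlet form is $\mc E_\SW(f)=\nu(\Var(f\mid\omega))$. We need the following version of a comparison of Ullrich \cite{U1}:
\begin{equation}\label{comp}
\mc E_\HB(f)\;\le\;e^{2d\beta}L^d\,\mc E_\SW(f)\;.
\end{equation}
To prove it, fix $x$ and let $\bar f$ be the uniform average of $f$ over $\sigma_x$. When $x$ is isolated in $\omega$, the mean of $f$ given $\omega$ and the other spins is $\bar f$. Given $\sigma$, the vertex $x$ is isolated with probability at least $e^{-2d\beta}$. Hence
\[
\mc E_\SW(f)\;\ge\;e^{-2d\beta}\mu\big((f-\bar f)^2\big)\;\ge\;e^{-2d\beta}\mu(\Var_xf)\;,
\]
and \eqref{comp} follows by summing over $x$.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $H(\omega)=\mathbf 1\{|\omega|\ge|E|/2\}$ and $f_*=\nu(H\mid\sigma)$. Given $\sigma$, the bonds are independent. Changing one of them can alter $H$ only on $\mc M$. By the Efron--Stein inequality,
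\begin{equation}\label{test}
\mc E_\SW(f_*)\;\le\;\nu\big((f_*-H)^2\big)\;\le\;|E|\,\phi(\mc M)\;.
\end{equation}
The right-hand side tends to zero by the second assertion of Proposition \ref{p-b}. By (P3), $\Var_\mu f_*$ is therefore bounded away from zero. With \eqref{P} and \eqref{comp}, we obtain
\[
e^{-(2\tau+o(1))\Sigma}\;\le\;\frac1{t^\HB_{\rm rel}}\;\le\;\frac{O(L^d)}{t^\SW_{\rm rel}}\;\le\;O(L^{2d})\,\phi(\mc M)\;.
\]
The first assertion of Proposition \ref{p-b} gives the limits for $t_{\rm rel}$. Those for $t_{\rm mix}$ follow because $c\,t_{\rm rel}\le t_{\rm mix}\le O(L^d)\,t_{\rm rel}$ for these reversible chains.

The second assertion gives $2\tau\ge(2-4\eta)(\beta/2-C)$ for $q$ large in terms of $\eta$. Together with Proposition \ref{p-s}, this proves the statements about $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\mc L$ and $\mc E$ be the generator and the Dirichlet form of either dynamics. Inner products and norms are those of $L^2(\mu)$. Let $\psi$ be $\chi$ centred and normalized. It is uniformly bounded by \eqref{ph}. Define $\vartheta>0$ and $R$ by
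\[
(1-\vartheta\mc L)R\;=\;\psi\;,\qquad\langle\psi,R\rangle\;=\;\tfrac12\;.
\]
By the spectral theorem, $\vartheta$ exists, is unique, and is at most $t_{\rm rel}$.

We next bound $\vartheta$ from below. The quadratic form
\[
Q(f)\;=\;\|f\|^2-\langle f,(1-\vartheta\mc L)^{-1}f\rangle
\]
satisfies $0\le Q(f)\le\min\{\|f\|^2,\vartheta\mc E(f)\}$. Both $H$ and $\chi$ equal $\mathbf 1_{\Omega_1}$ with probability tending to one. By \eqref{comp}, \eqref{test} and Proposition \ref{p-b}, an affine function $f$ of $f_*$ satisfies $\|f-\psi\|\to0$ and $\mc E(f)\le e^{-(2\tau-o(1))\Sigma}$. Then
\[
\tfrac12\;=\;Q(\psi)\;\le\;2\vartheta\,\mc E(f)+o(1)\;.
\]
Hence $\vartheta=e^{(2\tau+o(1))\Sigma}$.

The function $R$ is symmetric, centred and uniformly bounded, and $\mc E(R)\le1/\vartheta$. Since $\tau>0$, \eqref{WP} and \eqref{comp} show that $R$ is asymptotically a function of $\chi$. As $\mu(R\mid\chi)=\langle R,\psi\rangle\psi$, this means that $\|R-\psi/2\|\to0$. If $m_L$ is the spectral measure of $\psi$ for $-\vartheta\mc L$, then
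\[
\int\Big(\frac1{1+x}-\frac12\Big)^2m_L(dx)\;\longrightarrow\;0\;.
\]
Thus $m_L$ converges to the point mass at $1$. With $\theta_L=(q+1)\vartheta$, we get
\[
\big\|e^{t\theta_L\mc L}\psi-e^{-(q+1)t}\psi\big\|\;\longrightarrow\;0\;,\qquad t\ge0\;.
\]

Every function of $\chi$ is affine in $\psi$. By \eqref{ph}, the semigroup therefore acts on such functions as that of the limiting chain, up to $o(1)$ in $L^2(\mu)$. Iterating with the Markov property gives convergence of the finite-dimensional distributions under $\mu$. Conditioning on $\chi(\sigma(0))=a$ completes the proof.
\end{proof}

\appendix

\section{Geometry of the torus}

\subsection*{Nearly optimal bisections}
We use the edge-isoperimetric inequality of Bollob\'as and Leader \cite{BL}. A set $U\subset(\Z/L\Z)^n$ of density $\rho\le1/2$ satisfies
\begin{equation}\label{BL}
|\partial U|\;\ge\;2L^{n-1}\min_{1\le k\le n}k\rho^{1-1/k}\;.
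\end{equation}
The minimum is at least $\rho^{1-1/n}$. It is also at least $\min\{1,4\rho\}$, because $k4^{1/k}\ge4$ for integers $k\ge1$.

\begin{lem}\label{l-g}
For every $\eta>0$ there exists $\delta>0$ such that the following holds for large $L$. Let $U\subset\T$ have density within $2\delta$ of $1/2$, and let $P(U)\le2+\delta$. Then there are a direction and an integer height $z$ such that the density of $U$ is at least $1-\eta$ in each layer within $L/8$ of $z$, and at most $\eta$ in each layer within $L/8$ of $z+L/2$.
\end{lem}

\begin{proof}
Suppose not, and take counterexamples with $\delta\to0$ and $L\to\infty$. We pass to subsequences freely. Let $i$ minimize $P_i(U)$, and let $P_i(U)\to2m$. Since $P(U)\ge(d-3/4)P_i(U)$, we have $m\le4/9$.

We first show that $m=0$. Write the density of $U$ in a uniformly chosen layer orthogonal to direction $i$ as $1/2+x$. In the limit, $x$ has mean zero and takes values in an interval of length $m$. Applying \eqref{BL} in each layer gives
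\[
\lim\sum_{j\ne i}P_j(U)\;\ge\;2-2\,\mathbb E(4|x|-1)_+\;.
\]
Since $m<1/2$, the variable $x$ can leave $[-1/4,1/4]$ on one side only. If it does, we may assume that $x\in[y-m,y]$ with $1/4<y\le m$. By convexity,
\[
\mathbb E(4|x|-1)_+\;\le\;(4y-1)\,\frac{m-y}m\;\le\;\frac{(4m-1)^2}{16m}\;\le\;\frac m5\;.
\]
The last step uses $4m-1\le7m/4$. In all cases,
\[
2\;\ge\;\lim P(U)\;\ge\;2-\frac{2m}5+\frac m2\;,
\]
so $m=0$. Hence $\lim\sum_jP_j(U)\le2$.

By compactness in $BV$, the rescaled indicators of $U$ converge in $L^1$ to an indicator $f$ on the unit torus. It has mean $1/2$, and its directional variations satisfy $\sum_j\|\partial_jf\|\le2$. On a line where $f$ is not constant, its variation is at least $2$ and its variance is at most $1/4$. By the Efron--Stein inequality,
\[
\tfrac14\;=\;\Var f\;\le\;\sum_j\mathbb E\Var_jf\;\le\;\tfrac18\sum_j\|\partial_jf\|\;\le\;\tfrac14\;.
\]
Equality forces $f$ to be a sum of functions of one coordinate. Since $f$ takes two values, it depends on a single coordinate. It is therefore the indicator of a slab of width $1/2$.

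In that direction, the layer densities of $U$ converge in $L^1$ to the indicator of an interval. Their total variation is at most $2+o(1)$, and the two jumps use all of it. So they converge uniformly away from the jumps, which is a contradiction.
\end{proof}

\subsection*{Hulls}
A small contour may be viewed as a subset of $\Z^d$. Its hull is the complement of the infinite component of $\gamma^c$.

\begin{lem}\label{l-hull}
The hulls of two small contours are nested or at distance at least $2$. The set $\mc H^c$ is connected.
\end{lem}

\begin{proof}
Let $\gamma,\gamma'$ be distinct small contours. We may assume that they lie in a common box of side $3r$. The $1$-neighbourhood of $\gamma'$ is connected and avoids $\gamma$. If it lies in a finite component of $\gamma^c$, then $\bar\gamma'\subset\bar\gamma$. The same holds with the roles exchanged.

Otherwise each neighbourhood avoids the other hull. The outer $*$-boundary of $\bar\gamma$ lies in the $1$-neighbourhood of $\gamma$, so it avoids $\bar\gamma'$. The set $\bar\gamma'$ is $*$-connected and is not contained in $\bar\gamma$. It is thus at distance at least $2$ from $\bar\gamma$.

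The outer $*$-boundary of a maximal hull therefore lies in $\mc H^c$. This boundary is connected by \cite{Ti}. Any path between two vertices of $\mc H^c$ can be diverted along these boundaries.
\end{proof}

\end{document}
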